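\documentclass[10pt, leqno]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\titleformat{\section}[block]{\scshape\filcenter}{\thesection.}{3pt}{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\operatorname{reg}}

\title{\large{\textbf{CANONICAL NEIGHBORHOODS WITHOUT PINCHING FOR MEAN CURVATURE FLOW OF TWO-SPHERES IN HIGHER CODIMENSION}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

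\begin{abstract}
We prove that the mean curvature flow of any two-sphere in $\R^4$ or $\R^5$ with entropy less than $2$ has only round spherical and cylindrical singularities, and has codimension one canonical neighborhoods until it becomes extinct. No curvature pinching or genericity is assumed. The main step is a classification of the genus zero shrinkers, compact or not, of entropy less than $2$. In arbitrary codimension, the same results hold with $\frac{27}{16}$ in place of $2$.
\end{abstract}

\section{Introduction}

In this paper, we study singularities of the mean curvature flow of surfaces in $\R^N$ without any pointwise condition on the curvature. The existing theory of canonical neighborhoods in higher codimension rests on pinching. Andrews and Baker \cite{AB10} found that $|A|^2 \leq c|H|^2$ is a preserved condition for $n$-dimensional submanifolds when $c \leq \frac{4}{3n}$. Under a condition of this type, and for $n \geq 5$, Naff \cite{Naf23} proved that every region of high curvature is modeled on an ancient solution of codimension one. See \cite{LN20} for flows with surgery and \cite{Lyn26, Cho26} for recent extensions. For surfaces, the Andrews--Baker condition forces convergence to a round point, so it says nothing about flows which form necks.

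In $\R^3$, topology can take the place of pinching. Brendle \cite{Bre16} proved that the plane, the sphere and the cylinder are the only embedded shrinkers of genus zero. Together with the work of Bamler and Kleiner \cite{BK23} and of Choi, Haslhofer and Hershkovits \cite{CHH22}, this describes all singularities of the flow of an embedded two-sphere. Brendle's proof depends on the fact that a surface separates $\R^3$. In higher codimension, embeddedness is not preserved, and there are many more shrinkers of genus zero, such as Calabi's minimal two-spheres \cite{Cal67}. Colding and Minicozzi \cite{CM19} bounded the entropy and codimension of closed stable shrinking surfaces in terms of the genus, and Lee \cite{Lee21} proved compactness theorems for shrinking surfaces of low entropy.

There is a natural preserved substitute for embeddedness, namely that the entropy $\lambda$ be less than $2$, the density of a double point. For comparison, the round sphere has entropy $4/e \approx 1.47$ and the round cylinder has entropy $\sqrt{2\pi/e} \approx 1.52$. Our purpose is to show that for two-spheres in codimensions two and three this condition is all that is needed. Set
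\[
\Lambda_N := 2 \quad \text{if } N \leq 5, \qquad \Lambda_N := \tfrac{27}{16} \quad \text{if } N \geq 6 .
\]

\begin{theorem}\label{main}
Let $M_0 \subset \R^N$ be a smoothly embedded two-sphere with $\lambda(M_0) < \Lambda_N$, and let $\cM$ be any weak flow starting from $M_0$.
\begin{enumerate}
\item[(i)] Every tangent flow at every singular point of $\cM$ is a round sphere or a round cylinder of multiplicity one. The regular part of every time slice has genus zero.
\item[(ii)] For every $\eps > 0$ there is $\hat r > 0$ such that the following holds. If $(x_0,t_0)$ is a regular point with $Q := |A|(x_0,t_0) \geq \hat r^{-1}$, then the flow, dilated by $Q$ about $(x_0,t_0)$, is $\eps$-close on $B_{1/\eps} \times [-1/\eps, 0]$ to an ancient model solution.
\end{enumerate}
\end{theorem}

A \textit{weak flow} is a unit-regular, cyclic, integral Brakke flow. One always exists, and it extends the smooth flow. An \textit{ancient model solution} is a shrinking round sphere, a shrinking round cylinder, a bowl soliton or an ancient oval, lying in a three-dimensional affine subspace. Theorem \ref{main} is derived from the following extension of Brendle's theorem.

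\begin{theorem}\label{shrinkers}
A shrinker $\Sigma \subset \R^N$ of genus zero with $\lambda(\Sigma) < \Lambda_N$ lies in a three-dimensional subspace, and is a plane, a round sphere or a round cylinder.
\end{theorem}

To prove Theorem \ref{shrinkers}, we show that if $\Sigma$ spans four or more dimensions, then some hyperplane through the origin cuts it into at least four pieces. The number $2$ then comes from the following inequality, which holds in all dimensions and is an equality for half-planes.

\begin{theorem}\label{half}
Let $\Sigma^n \subset \R^{n+3}$ be a shrinker and let $\Omega$ be a connected component of $\Sigma \cap \{x_1 > 0\}$. Then
\[
(4\pi)^{-\frac n2} \int_\Omega e^{-\frac{|x|^2}{4}} \geq \frac12 .
\]
\end{theorem}

We expect Theorems \ref{main} and \ref{shrinkers} to hold with $\Lambda_N = 2$ for all $N$, but we have not proved this. For $N \geq 6$ we replace Theorem \ref{half} by a cruder heat kernel estimate.

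Our nodal arguments descend from the eigenvalue multiplicity bounds of Cheng \cite{Che76} and of Hoffmann-Ostenhof, Hoffmann-Ostenhof and Nadirashvili \cite{HHN99} for closed surfaces of genus zero. Very recently, S. Wang \cite{WanS26} obtained an entropy rigidity theorem for self-shrinking two-spheres in arbitrary codimension, also drawing on \cite{HHN99}, and we claim no priority for closed shrinkers. To control the flow, however, one must classify the noncompact shrinkers as well. We do this with a winding number to which every end contributes a multiple of three. Theorem \ref{half} is a counterpart of Ehrhard's Gaussian Faber--Krahn inequality \cite{Ehr84}. Its proof uses the normal exponential map in the manner of Brendle's logarithmic Sobolev inequality \cite{Bre22}; see \cite{HX26} for related recent work on Euclidean inequalities in low codimension.

Section \ref{prelims} collects background and describes the ends of a shrinker of entropy less than $2$. Theorems \ref{half}, \ref{shrinkers} and \ref{main} are proved in Sections \ref{sec-half}, \ref{sec-shrinkers} and \ref{sec-main}. The Appendix contains a codimension reduction lemma for ancient weak flows.

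\section{Preliminaries}\label{prelims}

For $t < t_0$, let $\rho_{x_0,t_0}(x,t) := \frac{1}{4\pi(t_0-t)} \exp\big(-\frac{|x-x_0|^2}{4(t_0-t)}\big)$. The entropy $\lambda$ of a surface, or of a measure, is the supremum of the integrals of these Gaussians \cite{CM12}. It is nonincreasing along the flow.

A \textit{shrinker} is a smooth, properly embedded submanifold $\Sigma^n$ without boundary, of finite entropy, which satisfies $\vec H = -\frac12 x^\perp$. Outside of Section \ref{sec-half}, $n = 2$. We write $\gamma$ for the measure $(4\pi)^{-n/2} e^{-|x|^2/4}\, d\mathcal H^n$ on $\Sigma$. Then $\lambda(\Sigma) = \gamma(\Sigma)$ (see \cite{CM12, CM19}). Each component therefore has measure at least $1$, so a shrinker with $\lambda < 2$ is connected. The operator $\cL := \Delta - \frac12 \langle x, \nabla \cdot\rangle$ is symmetric with respect to $\gamma$, and every linear function $u$ satisfies $\cL u = -\frac12 u$ on $\Sigma$. Shrinkers are real analytic.

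We say a surface has \textit{genus zero} if any two loops in it have even intersection number.

\begin{theorem}[S. Brendle \cite{Bre16}]\label{brendle}
A shrinker of genus zero in $\R^3$ is a plane, a round sphere or a round cylinder.
\end{theorem}

Let $\cM = \{\mu_t\}$ be a two-dimensional integral Brakke flow of bounded entropy. A point of its spacetime support is \textit{regular} if the flow is smooth, embedded and of multiplicity one in a spacetime neighborhood, and \textit{singular} otherwise. We write $\reg M_t$ for the set of regular points at time $t$. The flow is \textit{unit-regular} if all points of Gaussian density $\Theta = 1$ are regular, and \textit{cyclic} if almost every slice has zero boundary mod $2$. By a weak flow starting from $M_0$ we mean one that agrees with the smooth flow for a short time. Its spacetime support is compact. We write $\cM_{X,r}$ for the flow obtained by moving $X$ to the spacetime origin and dilating parabolically by $r^{-1}$. The words \textit{$\eps$-close} refer to graphical closeness in $C^{[1/\eps]}$, with multiplicity one.

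For the existence of weak flows and the following standard facts, see \cite{Ilm94, Whi05, Whi09} and \cite[Section 2]{CHH22}.
\begin{enumerate}
\item[(F1)] If $f \geq 0$ is a convex function of polynomial growth, then $\int f \rho_{x_0,t_0}\, d\mu_t$ is nonincreasing in $t$. If $(x_0,t_0)$ is in the support, this integral is at least $f(x_0)$.
\item[(F2)] A sequence of weak flows with uniformly bounded entropy subconverges to a weak flow. The Gaussian density is upper semicontinuous under this convergence, and the convergence is smooth near regular points of the limit.
\end{enumerate}

\begin{theorem}[K. Choi, R. Haslhofer, O. Hershkovits \cite{CHH22}]\label{chh}
A nonempty ancient weak flow in $\R^3$ with entropy at most $\sqrt{2\pi/e}$ is a static plane or an ancient model solution.
\end{theorem}

The next lemma is well known.

\begin{lemma}[smoothness of tangent flows]\label{smooth}
Every tangent flow of a weak flow with entropy less than $2$ is given for $t<0$ by $\sqrt{-t}\,\Sigma$, with multiplicity one, where $\Sigma$ is a shrinker.
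\end{lemma}

\begin{proof}
The slice at $t = -1$ is an integral varifold with $\vec H = -\frac12 x^\perp$. Each of its tangent cones is the cone over a geodesic net \cite{AA76}, has zero boundary mod $2$ \cite{Whi09}, and has density less than $2$ everywhere. So the edges of the net have multiplicity one, and every vertex has even degree less than $4$. The net is thus a disjoint union of great circles, and the density bound at the origin allows only one. Allard's theorem now applies.
\end{proof}

We will need to know the ends of a shrinker. In $\R^3$, the following description is a special case of a theorem of L. Wang \cite{WanL16}.

\begin{lemma}[structure of ends]\label{ends}
Let $\Sigma$ be a shrinker with $\lambda(\Sigma) < 2$. Outside a compact set, $\Sigma$ is a finite disjoint union of annuli $\mathcal E$, each of one of the following types.
\begin{itemize}
\item Cylindrical: there is a unit vector $e$ such that, along any sequence $L \to \infty$, the surfaces $\mathcal E - Le$ subconverge smoothly to a round cylinder with axis $\R e$.
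\item Conical: away from the origin, the flow $\sqrt{-t}\,\mathcal E$ extends smoothly to $t=0$, where it is the cone over a real analytic simple closed curve $\Gamma \subset S^{N-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the flow $M_t = \sqrt{-t}\,\Sigma$ and a unit vector $e$. The limits of $\Sigma - Le$ are the time $-1$ slices of the tangent flows at $(e,0)$. By Lemma \ref{smooth}, whose proof involves only negative times, they are shrinkers or empty, and the convergence is smooth. At a point $Le + z \in \Sigma$ we have $Le^\perp = -2\vec H - z^\perp$, so each limit splits off the line $\R e$. Shrinking curves are planar, and the embedded ones are lines and round circles \cite{AL86}. Hence $\Theta(e,0)$ is $0$, $1$ or $\sqrt{2\pi/e}$.

If $\Theta(e,0) = 0$, the flow avoids a neighborhood of $(e,0)$. If $\Theta(e,0) = 1$, then by \cite{Whi05} the flow near $e$ is a single graph which is smooth up to $t = 0$. Its final slice is invariant under dilations. It is also real analytic, since smooth solutions of the flow are analytic in space \cite{Fri58}.

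In the third case, suppose $x_j \in \Sigma$, $|x_j| \to \infty$ and $x_j/|x_j| \to e$. We claim that the distance $d_j$ from $x_j$ to $\R e$ is bounded. If $d_j \to \infty$, dilate the flow about $(e,0)$ by $|x_j|/d_j$. The points $(x_j/|x_j|, -|x_j|^{-2})$ of the flow then subconverge to a point at time $0$ which has unit distance from the axis of a shrinking cylinder. The density there is zero, contradicting upper semicontinuity. So, far out in a conical neighborhood of $e$, the surface $\Sigma$ is a single cylindrical annulus. In particular, $e$ is isolated in the compact set $Z := \{e : \Theta(e,0) \geq 1\}$.

It follows that $Z$ consists of finitely many such points and finitely many closed analytic curves. The lemma follows from the compactness of $S^{N-1}$.
\end{proof}

\begin{lemma}[unique continuation from infinity \cite{Ber20}]\label{uc}
Let $\Sigma$ be as in Lemma \ref{ends}. A linear function which vanishes on the curve $\Gamma$ of a conical end vanishes on $\Sigma$.
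\end{lemma}

\begin{proof}
Put $r = |x|$. On the end, $|A| + |x^\perp| = O(r^{-1})$. Hence $|\nabla r| = 1 + O(r^{-4})$ and $\nabla^2 r^2 = 2g + O(r^{-2})$, which is the definition of a weakly conical end in \cite{Ber20}. By \cite[Theorem 1.2]{Ber20}, a solution of $\cL u = -\frac12 u$ on such an end with $|\nabla u|$ bounded and $u = o(r)$ vanishes near infinity. We conclude by analyticity.
\end{proof}

\section{Proof of Theorem \ref{half}}\label{sec-half}

We will move balls toward $\Omega$ until they touch it. The balls tangent to the hyperplane $\{x_1 = 0\}$ give an integral identity on $\Omega$, with a weight that we cannot control. These balls belong to a one-parameter family of such families. In codimension three, differentiating the identity in the parameter turns the weight into a constant.

Write points of $\R^{n+3}$ as $Y = (h,y)$ with $y \in \R^{n+2}$, and points of $\Sigma$ as $x = (u,x')$. Thus $u > 0$ on $\Omega$ and $u = 0$ on $\partial\Omega$. For a unit normal vector $\omega$ at $x$, put $a := \langle \omega, e_1\rangle$. Let $B$ be the set of pairs $(x,\omega)$ with $x \in \Omega$ and $|a| < 1$. We equip it with the measure $d\omega\, d\gamma$, where $d\omega$ is area on the unit normal two-sphere.

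\underline{Step 1:} We first set up the change of variables. For $(x,\omega) \in B$ and $r > 0$, let $Y = (h,y) := x + r\omega$ and
\[
S := h^2 - r^2 = u^2 + 2uar - (1-a^2)r^2 .
\]
Let $\kappa_1, \dots, \kappa_n$ be the eigenvalues of $\langle A, \omega\rangle$. Define
\[
\vartheta(x,\omega,r) := \prod_{i=1}^n (1 - r\kappa_i)\, e^{r\kappa_i}
\]
if $x$ is a nearest point of $\bar\Omega$ to $Y$, and $\vartheta := 0$ otherwise. If $x$ is a nearest point for some $r$, then it is one for all smaller $r$, and $1 - r\kappa_i \geq 0$. Each factor is nonincreasing in $r$. Hence
\begin{equation}\label{mono}
0 \leq \vartheta \leq 1, \qquad \vartheta \text{ is nonincreasing in } r .
\end{equation}

For $s \geq 0$, let $B_s := \{(x,\omega) \in B : (1-a_+^2)s < u^2\}$, where $a_+ := \max\{a,0\}$. Note that $B_0 = B$. On $B_s$, the larger root of the equation $S = s$ is positive and equals
\[
r_s = \frac{u(a+\delta)}{1-a^2}, \qquad \delta := \sqrt{1 - (1-a^2)s/u^2} \in (0,1].
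\]
At this root, $\partial_r S = -2u\delta$. Let $y_s : B_s \to \R^{n+2}$ be the value of $y$ at $r = r_s$.

The map $(x,\omega,r) \mapsto Y$ has Jacobian $r^2 \prod |1 - r\kappa_i|$. Since $dr = \langle \omega, dY\rangle$, we have
\[
dS \wedge dy = 2(h - ar)\, dh \wedge dy = 2u\, dh\wedge dy .
\]
Dividing by $|\partial_r S|$, we see that the Jacobian of $y_s$ is $w_s \prod|1 - r_s\kappa_i|$, where $w_s := r_s^2/\delta$. The shrinker equation gives
\[
S + |y|^2 = |Y|^2 - r^2 = |x|^2 - 4r\sum \kappa_i .
\]
Therefore the area formula yields
\begin{equation}\label{area}
I(s) := \int_{B_s} w_s\, \vartheta(r_s)\, d\omega\, d\gamma = (4\pi)^{-\frac n2} e^{-\frac s4} \int_{\R^{n+2}} \nu_s(y)\, e^{-\frac{|y|^2}{4}}\, dy .
\end{equation}
Here $\nu_s(y)$ is the number of $(x,\omega) \in y_s^{-1}(y)$ for which $x$ is a nearest point of $\bar\Omega$ to $x + r_s\omega$.

\underline{Step 2:} We claim that
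\begin{equation}\label{cover}
I(0) \geq 4\pi, \qquad I(s) \leq 4\pi e^{-\frac s4} \quad \text{for almost every } s > 0 .
\end{equation}
Consider the locally Lipschitz function
\[
\sigma(h,y) := h^2 - \operatorname{dist}(Y,\bar\Omega)^2 = \max_{x \in \bar\Omega}\big(2hu - u^2 - |x'-y|^2\big).
\]
Suppose $y$ lies outside the null set $\{x' : x \in \Sigma\}$. The function $(u^2 + |x'-y|^2)/2u$ on $\Omega$ tends to infinity at $\partial\Omega$ and at infinity. So it attains its minimum $h > 0$ at some $x \in \Omega$. Then $\sigma(h,y) = 0$, and $x$ is a nearest point to $Y = (h,y)$. Hence $Y = x + r\omega$ with $\omega$ normal and $S = 0$, and $|a| < 1$ because $y \neq x'$. This shows that $\nu_0 \geq 1$ almost everywhere.

Now let $s > 0$. Every pair counted by $\nu_s(y)$ gives a point $Y = (h,y)$ with $\sigma(Y) = s$. Where $\sigma$ is positive it is strictly increasing in $h$, so $Y$ is determined by $(s,y)$. If $\nu_s(y) \geq 2$, then $Y$ has two nearest points. Such $Y$ form a null set, and so do their images under $Y \mapsto (\sigma(Y),y)$. Thus $\nu_s(y) \leq 1$ for almost every $(s,y)$. In view of \eqref{area}, this proves \eqref{cover}.

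\underline{Step 3:} Finally, we estimate $I(0) - I(s)$ from above. On $B_s$ we have $s = u^2(1-\delta^2)/(1-a^2)$, and so
\[
w_0 - w_s = \frac{u^2}{(1-a^2)^2}\Big((1+a)^2 - \frac{(a+\delta)^2}{\delta}\Big) = \frac{s}{1+\delta}\cdot\frac{\delta - a^2}{\delta(1-a^2)} \leq \frac{s}{1+\delta}.
\]
Since $r_s \leq r_0$, it follows from \eqref{mono} that
\[
w_0\vartheta(r_0) - w_s\vartheta(r_s) \leq (w_0 - w_s)\vartheta(r_0) \leq \frac{s}{1+\delta} \qquad \text{on } B_s .
\]
On $B \setminus B_s$ we have $u^2 \leq s$, and we use the bound $w_0\vartheta(r_0) \leq w_0 = u^2/(1-a)^2$. Fix $x$. Where $a \leq \frac12$, this bound is at most $4s$. Where $a > \frac12$, we have $1 - a \geq u^2/2s$. The latter case occurs only if $|e_1^\perp| > \frac12$, and the push-forward of $d\omega$ by $a$ then has constant density $2\pi/|e_1^\perp| \leq 4\pi$ on its support. So the integral of $w_0$ over the fiber of $B \setminus B_s$ is at most $16\pi s + 8\pi s$. Altogether,
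\[
\frac{I(0) - I(s)}{s} \leq \int_{B_s} \frac{d\omega\, d\gamma}{1+\delta} + 24\pi\, \gamma(\Omega \cap \{u^2 \leq s\}).
\]
As $s \to 0$, the right-hand side tends to $2\pi\gamma(\Omega)$ by dominated convergence. By \eqref{cover}, for almost every $s$ the left-hand side is at least $4\pi(1 - e^{-s/4})/s$, which tends to $\pi$. Hence $\gamma(\Omega) \geq \frac12$. \qed

\section{Proof of Theorem \ref{shrinkers}}\label{sec-shrinkers}

Throughout this section, $\Sigma$ is a shrinker of genus zero with $\lambda(\Sigma) < 2$. Since $\Lambda_N$ is nonincreasing in $N$, we may assume that $\Sigma$ spans $\R^N$. The linear functions then restrict to an $N$-dimensional space $E$ of functions on $\Sigma$. We will show that $N \neq 4,5$, and that $\lambda(\Sigma) \geq \frac{27}{16}$ if $N \geq 6$. Theorem \ref{shrinkers} then follows from Theorem \ref{brendle}.

By Lemma \ref{ends}, adding one point at each end turns $\Sigma$ into a topological sphere $\hat\Sigma$. The \textit{nodal domains} of $u \in E \setminus\{0\}$ are the components of $\Sigma \cap \{u \neq 0\}$. Both signs occur, since $\int u\, d\gamma = 0$.

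We say $u$ has \textit{$2j$ alternating arcs} at $p \in \hat\Sigma$ if there are $2j$ disjoint arcs in $\Sigma \setminus \{p\}$ issuing from $p$ on which $u$ is alternately positive and negative, in cyclic order. This holds if $u$ vanishes to order exactly $j$ at $p \in \Sigma$, because the leading Taylor polynomial of $u$ is then harmonic.

\begin{lemma}[crossings]\label{cross}
Suppose $u$ has $2j \geq 4$ alternating arcs at $p \in \hat\Sigma$. Then $u$ has at least three nodal domains. If it has exactly three, then $j = 2$ and $p$ is a boundary point of each of them.
\end{lemma}

\begin{proof}
If $u$ has at most three nodal domains, then all the arcs of one sign, say the positive ones, lie in a single domain. Any two negative arcs are separated in cyclic order by two positive arcs. Joining the latter within their domain gives a Jordan curve through $p$ which separates the former. So the negative arcs lie in $j$ different domains.
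\end{proof}

Now suppose $N \leq 5$. By Theorem \ref{half}, every nodal domain has measure at least $\frac12$. Hence \textit{every $u \in E\setminus\{0\}$ has at most three nodal domains.} Let $\cD$ be the set of unit vectors in $E$ which have two positive domains. The unit vectors with three domains form the disjoint union $\cD \cup (-\cD)$.

\begin{lemma}[persistence of nodal domains]\label{persist}
Suppose $N \leq 5$.
\begin{enumerate}
\item[(a)] The set $\cD$ is closed.
\item[(b)] Let $K$, $K'$ be compact subsets of the two positive domains of $u \in \cD$. If $v \in \cD$ is close to $u$, then $K$ lies in one positive domain of $v$ and $K'$ lies in the other.
\item[(c)] If every nonzero element of a subspace of $E$ has three nodal domains, then that subspace has dimension at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u \neq 0$. Its zero set has measure zero. So we can choose a compact connected set $K_i$ in each nodal domain, containing any given compact subset of that domain, such that $\gamma(\Sigma \setminus \bigcup K_i) < \frac12$. If $v$ is close to $u$, then $v$ has the sign of $u$ on each $K_i$. By Theorem \ref{half}, every nodal domain of $v$ meets, and hence contains, one of the $K_i$. This implies (a) and (b). For (c), the unit circle of a two-dimensional subspace would be the union of two disjoint closed sets which are exchanged by $u \mapsto -u$. This is impossible.
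\end{proof}

For $p \in \Sigma$, the space $E_p := \{u \in E : u(p) = 0,\ \nabla u(p) = 0\}$ has dimension at least $N-3$. By Lemmas \ref{cross} and \ref{persist}(c), its dimension is at most one. This rules out $N = 5$. The case $N = 4$ is the most delicate, and for it we need to count alternating arcs at a conical end.

\begin{lemma}[crossings at infinity]\label{cross-infinity}
Let $z \in \hat\Sigma$ be a conical end with curve $\Gamma$, and let $u \in E \setminus \{0\}$. Then $u|_\Gamma$ has a finite even number $2j$ of zeros, counted with multiplicity, and $u$ has $2j$ alternating arcs at $z$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{uc} and the analyticity of $\Gamma$. For small $t \leq 0$, the flow of the end meets the unit sphere in a curve $\Gamma_t(\theta)$ which is smooth in $(\theta,t)$, with $\Gamma_0 = \Gamma$. The end itself is parametrized by $\Gamma_t(\theta)/\sqrt{-t}$. Put $f(\theta,t) := u(\Gamma_t(\theta))$.

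Use the coordinates $(\varrho,\theta) \mapsto \varrho\,\Gamma_{t/\varrho^2}(\theta)$ on the flow. In these coordinates $u = \varrho f(\theta, t/\varrho^2)$. Since $u$ solves the heat equation along the flow, at $\varrho = 1$ we obtain
\[
f_t = b_0 f_{\theta\theta} + b_1 f_\theta + b_2 f + b_3\, t f_t + b_4\, t f_{t\theta} + b_5\, t^2 f_{tt},
\]
with smooth coefficients and $b_0 > 0$. Suppose $f(\cdot,0)$ has a zero of order $m$ at $\theta = 0$. Give $\theta$ weight one and $t$ weight two. The Taylor term of $f$ of lowest weight at $(0,0)$ solves $P_t = b_0(0,0)P_{\theta\theta}$, so it is determined by its restriction to $t = 0$. Therefore it has weight $m$, and $P(\cdot,-1)$ is a rescaled Hermite polynomial with $m$ simple real zeros.

Choose $m-1$ numbers $c$, one between each two consecutive zeros. Along the curves $\theta = c\sqrt{-t}$, for small $t<0$, the signs of $f$ alternate. They also alternate with the signs of $f(\cdot,0)$ on the two sides of $\theta = 0$. Do this at each zero of $f(\cdot,0)$, and add one curve $\theta = \text{const}$ between each two consecutive zeros. This gives $2j$ alternating arcs.
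\end{proof}

\begin{proposition}[codimension two]\label{four}
$N \neq 4$.
\end{proposition}

\begin{proof}
Suppose $N = 4$. Then each $E_p$ is a line, and it contains a unique element $u_p$ of $\cD$. Since $\cD$ is compact, uniqueness implies that $u_p$ is continuous in $p$. We will assign a winding number to loops of points $p$ and compute it in two ways. Identify $\hat\Sigma$ with $\mathbb C \cup \{\infty\}$ so that $\infty$ is a point of $\Sigma$. The ends are then finitely many points of $\mathbb C$.

\underline{Step 1:} We define the winding number. Let $\cP$ be the space of pairs $(p,u) \in \mathbb C \times \cD$ such that $p$ is a boundary point of both positive domains $P, P'$ of $u$. By Lemma \ref{cross}, $(p,u_p) \in \cP$ for all $p \in \Sigma \setminus \{\infty\}$. For $(p,u) \in \cP$, consider the nowhere vanishing function
\[
G(q,q') := \Big(\frac{(q-p)(q'-p)}{q-q'}\Big)^2, \qquad q \in P \setminus\{\infty\},\quad q' \in P' \setminus \{\infty\}.
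\]
It does not depend on the order of the two domains. A loop in $P \setminus \{\infty\}$ is disjoint from the connected set $P' \cup \{p\}$, so it winds equally often around $p$ and around $q'$. The same holds with the domains exchanged. Hence $G$ has a continuous logarithm, which is unique up to $2\pi i\mathbb Z$.

By Lemma \ref{persist}(b), any path of pairs $(q,q')$ for $(p,u)$ is also a path of pairs for all nearby points of $\cP$. So the logarithms form a covering space of $\cP$ with deck group $\mathbb Z$. Its monodromy is a homomorphism $W : H_1(\cP) \to \mathbb Z$.

Concretely, given a loop $(p_\theta,u_\theta)$ in $\cP$, choose a loop of unordered pairs $\{q_\theta,q'_\theta\}$ with one point in each positive domain of $u_\theta$. This is possible by Lemma \ref{persist}(b) and the connectedness of the domains. Then $W$ is the winding number of $G$ around $0$. The same pairs serve for all uniformly close loops in $\cP$, so these have the same $W$. For a loop in $\Sigma \setminus\{\infty\}$, we define $W$ through the map $p \mapsto (p,u_p)$.

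\underline{Step 2:} A large circle has $W = 4$. Indeed, $u_p$ is close to $u_\infty$ along it, so $q$ and $q'$ can be taken constant. They lie inside the circle.

\underline{Step 3:} A small loop around a cylindrical end has $W = 0$. Choose $L_k \to \infty$ such that $\mathcal E - L_ke$ converges to a cylinder. This cylinder spans a hyperplane $\{v = 0\}$, where $v \in E$ is a unit vector. Let $C_k$ be the cross-section $\mathcal E \cap \{\langle x,e\rangle = L_k\}$.

The linear function $u_p$ annihilates $T_p\Sigma$ and the position vector of $p$. By the shrinker equation, it also annihilates $\vec H(p)$. On a cylinder, the tangent plane and the mean curvature vector span the hyperplane. So, after passing to a subsequence and choosing the sign of $v$, we have $u_p \to v$ uniformly on the connected sets $C_k$. In particular $v \in \cD$, and $q$ and $q'$ can be taken constant and independent of $k$. For large $k$, the loop $C_k$ encloses neither of them.

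\underline{Step 4:} A small loop around a conical end $z$ has $W \in 3\mathbb Z$. Parametrize its curve $\Gamma$ by $\theta \in \R/2\pi\mathbb Z$. Let $D$ be an unordered triple of points of $\Gamma$, with repetitions allowed. Let $E_D$ be the space of $u \in E$ for which $u|_\Gamma$ vanishes on $D$ with the prescribed multiplicities. Then $\dim E_D \geq 1$. By Lemma \ref{cross-infinity}, every nonzero element of $E_D$ has at least four alternating arcs at $z$. By Lemmas \ref{cross} and \ref{persist}(c), $E_D$ is a line, it contains a unique $u_D \in \cD$, and $(z,u_D) \in \cP$. Uniqueness and Rolle's theorem show that $u_D$ is continuous in $D$.

Now let $p \to z$ with $p/|p| \to \Gamma(\theta)$, where we regard $p$ as a point of $\R^4$. Recall that $u_p$ annihilates the position vector, the tangent plane and the mean curvature vector at $p$. Any limit of $u_p$ therefore annihilates these for the cone at $\Gamma(\theta)$. Equivalently, it annihilates $\Gamma(\theta)$, $\Gamma'(\theta)$ and $\Gamma''(\theta)$. Thus $u_p \to u_{\{\theta,\theta,\theta\}}$. It follows that a small loop around $z$ has, up to orientation, the same $W$ as the loop $\theta \mapsto (z,u_{\{\theta,\theta,\theta\}})$. Deform the latter through the loops
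\[
\theta \mapsto (z, u_{\{\theta - \alpha,\, \theta,\, \theta + \alpha\}}), \qquad 0 \leq \alpha \leq \tfrac{2\pi}{3}.
\]
The final loop has period $\frac{2\pi}{3}$, so it is a loop traversed three times. This proves the assertion.

In $\Sigma \setminus \{\infty\}$, a large circle is homologous to the sum of small loops around the ends. Steps 2, 3 and 4 now give $4 \in 3\mathbb Z$, a contradiction.
\end{proof}

In the remaining codimensions, we estimate the trace of the heat kernel in the spirit of Cheng, Li and Yau \cite{CLY84}.

\begin{proposition}[codimension at least four]\label{six}
If $N \geq 6$, then $\lambda(\Sigma) \geq \frac{27}{16}$.
\end{proposition}

\begin{proof}
Fix $p \in \Sigma$. The Hessian at $p$ of an element of $E_p$ is trace-free, and $\dim E_p \geq 3$. So some $u \neq 0$ vanishes to order at least three at $p$. By Lemma \ref{cross}, it has four distinct nodal domains $\Omega_1, \dots, \Omega_4$. Let $V$ be the span of $E$ and the functions $u\mathbf 1_{\Omega_i}$, $i = 1,2,3$. No nonzero element of $E$ vanishes on $\Omega_4$, so $\dim V = N + 3 \geq 9$. Integration by parts shows that the quadratic form $\int (|\nabla f|^2 - \frac12 f^2)\, d\gamma$ vanishes identically on $V$.

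Let $\beta_0 \leq \beta_1 \leq \cdots$ be the Dirichlet eigenvalues of $-\cL$ on a smooth compact domain $U \subset \Sigma$. Cutting off the constants and the elements of $V$, we find that $\beta_0 \to 0$ and $\limsup \beta_8 \leq \frac12$ as $U$ exhausts $\Sigma$.

Let $0 < q < 1$, and let $K$ be the Dirichlet heat kernel of $\cL$ on $U$ at time $-2\log q$, with respect to $\gamma$. Suppose $f \geq 0$ solves the Dirichlet heat equation for $\cL$, and extend it by zero. Then $f(x/\sqrt{-t}, -\log(-t))$ is a subsolution of the heat equation on $\sqrt{-t}\,\Sigma$. Huisken's weighted monotonicity formula between the times $-1$ and $-q^2$ gives
\[
K(x,y) \leq \frac{1}{1-q^2}\exp\Big(\frac{|y|^2}{4} - \frac{|y - qx|^2}{4(1-q^2)}\Big).
\]
Integrating over the diagonal, we obtain
\[
\sum_k q^{2\beta_k} \leq \frac{1}{4\pi(1-q^2)} \int_\Sigma \exp\Big(-\frac{1-q}{1+q}\,\frac{|x|^2}{4}\Big) \leq \frac{\lambda(\Sigma)}{(1-q)^2}.
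\]
Hence $\lambda(\Sigma) \geq (1+8q)(1-q)^2$. Take $q = \frac14$.
\end{proof}

This completes the proof of Theorem \ref{shrinkers}.

\section{Proof of Theorem \ref{main}}\label{sec-main}

Theorem \ref{shrinkers} identifies the tangent flows as long as the time slices have genus zero. We first pass from tangent flows to canonical neighborhoods, following the scheme of \cite{CHH22}. We then use the canonical neighborhoods to show that no genus is created at singular times. The idea of following loops backward in time goes back to White \cite{Whi95}.

\begin{definition}\label{round}
A scale $r$ is \textit{$\eps$-spherical} at $X$ if $\cM_{X,r}$ is $\eps$-close on $B_{1/\eps} \times [-9,-\frac19]$ to $\sqrt{-t}\,\Sigma$ for a spherical shrinker $\Sigma$. It is \textit{$\eps$-round} at $X$ if this holds with $\Sigma$ a round sphere or a round cylinder. A singular point is \textit{round} if all of its tangent flows are round spheres or round cylinders of multiplicity one.
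\end{definition}

\begin{proposition}[limit flows at round points]\label{limits}
Let $X$ be a round singular point of a weak flow $\cM$. Suppose $X_j \to X$ are points of the support, $s_j \to 0$, and $\cM_{X_j,s_j} \to \cN$. Then $\cN$ is a static plane or an ancient model solution.
\end{proposition}

\begin{proof}
We pass to subsequences freely. By the monotonicity formula, every blow-up limit along $X_j$ has entropy at most $\Theta(X) \leq \sqrt{2\pi/e}$. Fix a small $\eps > 0$ such that Lemma \ref{codim} in the Appendix applies with $2\eps$. By that lemma and Theorem \ref{chh}, a blow-up limit for which all large scales are $2\eps$-round at the origin is an ancient model solution.

Fix a small $r_0$, and let $r_j$ be the infimum of those $r$ for which every scale in $[r,r_0]$ is $\eps$-round at $X_j$. Since $X$ is round, $r_j \to 0$. If $r_j/s_j$ is bounded, we are done by the previous paragraph. So suppose $s_j/r_j \to 0$. The flows $\cM_{X_j,r_j}$ converge to an ancient model solution $\cN'$ whose support contains the origin. If the origin is a regular point of $\cN'$, then $\cN$ is a plane by (F2). The flow $\cN'$ is not a sphere or cylinder which is singular at the origin, since scales slightly below $r_j$ would then be $\eps$-round.

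It remains to consider the case that $\cN'$ is an oval which shrinks to a round point at the origin. Fix a small $c > 0$, and let $r'_j$ be the infimum of those $r$ for which every scale in $[r, cr_j]$ is $\eps$-spherical at $X_j$. Then $r'_j/r_j \to 0$. If $r'_j/s_j$ is bounded, we are done as before. Otherwise, $\cM_{X_j,r'_j}$ converges to an ancient model solution for which all large scales are $2\eps$-spherical. This must be a shrinking sphere. By the choice of $r'_j$, it is not singular at the origin, so $\cN$ is again a plane.
\end{proof}

The \textit{regularity scale} $R(X)$ of a regular point $X = (x,t)$ is the supremum of those $r$ for which the flow is regular, with $|A| \leq r^{-1}$, in $B_r(x) \times (t-r^2,t+r^2)$.

\begin{corollary}\label{models}
Suppose $\cM$ has entropy less than $2$, and regular points $X_j$ converge to a round singular point. Then $\cM_{X_j,R(X_j)}$ subconverges to an ancient model solution. The convergence is smooth on compact subsets of $\{t \leq 0\}$, and the limit has $|A| > 0$ at the origin.
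\end{corollary}

\begin{proof}
We have $R(X_j) \to 0$. By the curvature and entropy bounds, the origin is a regular point of the limit. The limit is not a plane, since (F2) would then contradict the definition of $R(X_j)$. So it is a model, by Proposition \ref{limits}. A model is smooth, with $|A| > 0$, until it becomes extinct.
\end{proof}

\begin{proposition}[the genus stays zero]\label{genus}
In the setting of Theorem \ref{main}, $\reg M_t$ has genus zero for all $t$, and every singular point is round.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of times at which $\reg M_t$ contains two loops with odd intersection number. This set is open and contains no small times. Let $T := \inf \mathcal T \in (0,\infty]$, so that $T \notin \mathcal T$.

\underline{Step 1:} Every singular point at a time $t_0 \leq T$ is round. By Lemma \ref{smooth}, a tangent flow there is generated by a shrinker $\Sigma$ with $\lambda(\Sigma) < \Lambda_N$. By (F2), each compact piece of $\Sigma$ embeds in $\reg M_t$ for some $t < t_0$. So $\Sigma$ has genus zero. It is not a plane, by unit-regularity, and Theorem \ref{shrinkers} applies.

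It remains to show that $T = \infty$. Suppose that $T < \infty$.

\underline{Step 2:} There is $c \in (0,1)$ such that every regular point $X = (x,t)$ with $t \leq T + c$ and $R(X) \leq c$ satisfies $|A|(X)R(X) \geq c$, together with one of the following:
\begin{enumerate}
\item[(a)] $\partial_t|A| \geq c|A|^3$ at $X$, where the derivative is taken along the normal trajectory;
\item[(b)] $x$ is interior to a closed disk $D \subset \reg M_t$ with $|A| \leq \frac12|A|(X)$ on $\partial D$;
\item[(c)] the component of $\reg M_t$ containing $x$ is a two-sphere.
\end{enumerate}
If not, counterexamples for $c = 1/j$ subconverge to a singular point at a time at most $T$. By Step 1, Corollary \ref{models} applies. The cylinder satisfies (a) for some $c>0$. The bowl satisfies (b) with strict inequality, since its curvature tends to zero at infinity. Spheres and ovals satisfy (c). In each case smooth convergence gives a contradiction.

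\underline{Step 3:} Choose $t_1 \in \mathcal T \cap (T,T+c)$ and two loops in $\reg M_{t_1}$ with odd intersection number. Let $K \geq 2/c$ bound $|A|$ on them. We will find $\eta > 0$ with the following property: if such a pair of loops with $|A| \leq K$ exists at a time $t \in (T,t_1]$, then one exists at every time in $[\max\{T,t-\eta\},t]$.

Let $Z$ be the compact set of points on the loops at which $|A| \geq \frac34 K$ and $\partial_t|A| \leq \frac c2|A|^3$. At these points $R \leq c$ and (a) fails. Also (c) fails, because neither loop is null-homotopic. Hence $Z$ is a finite union of compact sets $Z_i$, each in the interior of a disk $D_i$ with $|A| \leq \frac12 K$ on $\partial D_i$. Neither loop is contained in $D_i$. For each $i$ in turn, finitely many maximal subarcs of the loops in the interior of $D_i$ meet $Z_i$. Replace these by arcs of $\partial D_i$ with the same endpoints. This preserves the homotopy classes and the bound $|A| \leq K$.

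At every point of the new loops, either $|A| \leq \frac34 K$ or $\partial_t|A| \geq \frac c2|A|^3$. By Step 2, we also have $R \geq c/K$ there. Interior estimates then bound $\partial_t |A|^2$ and $\partial_t^2|A|^2$ uniformly near these points. So there is $\eta > 0$, independent of $t$ and of the loops, such that $|A| \leq K$ along their normal trajectories for a time $\eta$ into the past. The normal flow preserves the intersection number, so $\eta$ has the required property.

After finitely many steps we obtain $T \in \mathcal T$, a contradiction.
\end{proof}

Proposition \ref{genus} is assertion (i) of Theorem \ref{main}. If (ii) fails for some $\eps$, then it fails at regular points $X_j$ with $|A|(X_j) \to \infty$. These subconverge to a singular point, which is round. By Corollary \ref{models}, along a subsequence $|A|(X_j)R(X_j)$ has a positive limit, and the flows dilated by $|A|(X_j)$ converge smoothly on compact subsets of $\{t \leq 0\}$ to an ancient model solution. This contradiction completes the proof of Theorem \ref{main}.

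\section{Appendix: Codimension Reduction for Ancient Weak Flows}

Colding and Minicozzi \cite{CM20} showed, by counting caloric functions of linear growth, that a smooth ancient flow with a cylindrical tangent flow at $-\infty$ is a flow of hypersurfaces. We need the following variant for weak flows, and we prove it using their idea.

\begin{lemma}\label{codim}
For all sufficiently small $\eps > 0$, depending on $N$, the following holds. Let $\cN = \{\mu_t\}$ be an ancient weak flow in $\R^N$ with entropy at most $2$. If all large scales are $\eps$-round at the origin, then $\cN$ lies in a three-dimensional affine subspace.
\end{lemma}

\begin{proof}
For affine functions $f, g$, let $I_r(f,g) := \int fg\,\rho_{0,0}\, d\mu_{-r^2}$. By (F1), these quadratic forms are nondecreasing in $r$. We claim that if $\eps$ is small and the scale $r$ is $\eps$-round, then
\begin{equation}\label{det}
\det I_r \leq 2^{-9} \det I_{2r}
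\end{equation}
on every five-dimensional space of affine functions.

Suppose \eqref{det} fails for a sequence of flows with $\eps \to 0$. We may take $r = 1$. The form $I_2 \geq I_1$ is positive definite on the space in question, so we may choose an $I_2$-orthonormal basis. Let $f$ be a basis element, and let $(x,t)$ be in the support with $-4 < t < 0$. By (F1) applied to $|f|$, the Cauchy--Schwarz inequality and the entropy bound,
\[
f(x)^2 \leq \int \frac{\rho_{x,t}^2}{\rho_{0,0}}\, d\mu_{-4} \leq C(t)\exp\Big(\frac{|x|^2}{8 + 2|t|}\Big),
\]
where $C(t)$ is locally bounded. Affine functions solve the heat equation on the regular part of the flow. So the basis functions subconverge smoothly, for $-4 < t \leq -1$, to solutions of the heat equation on a shrinking sphere or cylinder. Since $8 + 2|t| > 4|t|$, the displayed bound shows that the matrices $I_r$ also converge for $1 \leq r < 2$. Their limits are at most the identity.

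On the sphere and on the cylinder, the first four eigenvalues of $-\cL$ are $0, \frac12, \frac12, \frac12$, and the rest are at least $1$. The heat flow from time $-r^2$ to time $-1$ therefore has singular values $1, r^{-1}, r^{-1}, r^{-1}$ in the Gaussian $L^2$ norms, followed by values at most $r^{-2}$. Hence, in the limit, $\det I_1 \leq r^{-10}\det I_r \leq r^{-10}$. Letting $r \to 2$ gives $\det I_1 \leq 2^{-10}$. This contradiction proves \eqref{det}.

Apply \eqref{det} to the span of $1$ and any four independent linear functions. The entropy bound gives $\det I_r \leq Cr^8$ for $r \geq 1$. On the other hand, \eqref{det} gives $\det I_{2^kr} \geq 2^{9k}\det I_r$ for large $r$ and all $k$. So $\det I_r = 0$ for all large $r$. It follows that the affine hull of the support of $\mu_{-r^2}$ has dimension at most three. It has dimension exactly three, because the scale $r$ is $\eps$-round. By (F1), the flow stays in this subspace at all later times. The subspace is therefore independent of $r$, and it contains $\cN$.
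\end{proof}

\end{document}
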